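\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Fr}{Fr}
\numberwithin{equation}{subsection}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{thm}[subsection]{Theorem}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}

\title{The descending chain condition for canonical volumes in char $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix a prime $p$, and consider smooth projective varieties of general type over algebraically closed fields of characteristic $p$. We show that their canonical volumes satisfy the descending chain condition in the following cases: in dimension at most $4$; in every dimension, within a birationally bounded class; in dimension $n$, if resolution of singularities holds in dimension less than $n$. The first two statements are unconditional and include $p=2,3,5$. In all three cases a fixed pluricanonical map is birational.
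\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A prime $p$ is fixed throughout. The letter $k$ denotes an algebraically closed field of characteristic (char) $p$, which is allowed to vary.

The work of Hacon--Xu \cite{HX} and Birkar \cite{Birkar} provides minimal models for $3$-folds in char $p>5$. The next problem in the classification is boundedness. It already appears in \cite{Birkar}, where the ACC for lc thresholds in dimension $3$ is deduced from boundedness results for surfaces. In characteristic $0$, the central statement is that volumes of (log) canonical divisors satisfy the descending chain condition (DCC). It goes back to Hacon--M$^{\rm c}$Kernan, Takayama and Tsuji \cite{HM,Takayama,Tsuji} for varieties, and to Hacon--M$^{\rm c}$Kernan--Xu \cite{HMX1,HMX2} for pairs.

These proofs use Kawamata--Viehweg vanishing, generic smoothness and invariance of plurigenera, all of which fail in char $p$. They also use resolution of singularities, even if one starts with smooth varieties, because the families of pluricanonical images have to be resolved. The closest results in char $p$ are those of Ekedahl, Alexeev and Hacon--Kov\'acs on surfaces \cite{Ekedahl,Alexeev,HK}, and those of Zhang on pluricanonical maps of certain $3$-folds of general type \cite{Zhang}. For $3$-folds of Fano type in large characteristic see \cite{Jiang}.\\

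{\textbf{\sffamily{Volumes of $4$-folds.}}} The first theorem has no restriction on $p$.

\begin{thm}\label{t-4}
The set of the numbers $\vol(K_X)$, where $X$ is a smooth projective variety of dimension $\le 4$ in char $p$, satisfies the DCC. In particular, its nonzero elements are bounded away from zero.

Moreover, there is $r$ depending only on $p$ such that $|lK_X|$ is birational whenever such an $X$ is of general type and $l\ge r$. Thus the $4$-folds of general type with bounded volume are birationally bounded.
\end{thm}

The proof is in Section \ref{s-proofs}. It uses neither the minimal model program nor resolution of $4$-folds.\\

{\textbf{\sffamily{Volumes in birationally bounded classes.}}} The next theorem holds in every dimension.

\begin{thm}\label{t-bounded}
Fix $n$ and $D$. Consider the smooth projective $n$-folds $X$ of general type in char $p$ which are birational to a subvariety of degree $\le D$ of a projective space. Then their volumes satisfy the DCC, and there is $r=r(n,D,p)$ such that $|lK_X|$ is birational for $l\ge r$.
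\end{thm}

This is proved in Section \ref{s-families}. In characteristic $0$ one resolves the universal family and applies invariance of plurigenera (cf. \cite{HMX1}). Here we leave the family singular. We attach to every function field a ring of pluricanonical forms, the \emph{Mather ring}, which is the canonical ring when a smooth model exists. Its elements specialize to general fibres. On the other hand, it is closed under the trace of Frobenius, and this allows us to bound the volume of a special fibre by that of the generic fibre.\\

{\textbf{\sffamily{Higher dimensions.}}} Let $\mathrm{Res}_d$ be the following statement: if $F$ is a field of char $p$ with $[F:F^p]<\infty$, then every function field of transcendence degree $\le d$ over $F$ has a regular projective model. Cossart--Piltant \cite{CP} proved $\mathrm{Res}_3$.

\begin{thm}\label{t-n}
Assume $\mathrm{Res}_{n-1}$. Then the conclusions of Theorem \ref{t-4} hold in dimension $\le n$, with $r$ depending only on $n$ and $p$.
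\end{thm}

A proof of resolution over perfect fields of large characteristic is sketched in \cite{JS}, which also reports the release of a formal proof in every characteristic. We do not rely on these announcements.\\

{\textbf{\sffamily{Remarks on the proofs.}}} The Mather ring is modelled on Mather canonical divisors \cite{dFEI} and on Temkin's K\"ahler seminorms \cite{Temkin}. The extension result of Section \ref{s-extension} follows the induction with a fixed ample twist of Siu and P\u{a}un \cite{Siu,Paun}, with Fujita vanishing used as in \cite{Patakfalvi}. Section \ref{s-fibration} builds on the differentiation and gap arguments of \cite{EKL,HwK,AI}, on $F$-adjunction \cite{Schwede}, and on Frobenius--Seshadri constants \cite{MS}. The fibrations that arise may have non-reduced fibres. We control them through the behaviour of the canonical divisor under inseparable base change \cite{PW,JW}.

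The results fall short of the characteristic $0$ theory in three ways. We do not treat boundaries, so we do not obtain the ACC for lc thresholds. The constants are ineffective and may depend on $p$. Finally, for $n\ge5$ we have not removed $\mathrm{Res}_{n-1}$ from Theorem \ref{t-n}; it is used only in Proposition \ref{p-imperfect}.

\section{Preliminaries}

\subsection{Function fields and linear systems}\label{ss-systems}
A \emph{function field} $K/F$ is a finitely generated extension, where $F\supseteq\overline{\F}_p$ and $[F:F^p]<\infty$. We write $d$ for its transcendence degree, and define $N$ by $[K:K^p]=p^N$. We say $K/F$ is \emph{geometric} if $k\subseteq F$ and $K$ is finitely generated over $k$. In that case the $p$-bases of $K$ are its separating transcendence bases over $k$. A \emph{model} is a normal projective $F$-variety with function field $K$.

A \emph{linear system} is a nonzero finite-dimensional $F$-subspace $V$ of a one-dimensional $K$-vector space. We write $V^j$ for the span of the $j$-fold products. On a suitable model $V$ generates an invertible sheaf, and $\deg V$ is the top self-intersection number of this sheaf over $F$. We call $V$ \emph{birational} if the ratios of its elements generate $K$ over $F$. We have
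$$
\dim V^j\le \deg V\cdot j^d/d!+O(j^{d-1}),
$$
with equality if $V$ is birational. If $V$ is birational and $0\ne v\in V$, then $V/v$ contains a $p$-basis of $K$. Moreover, any finite subset of $K$ can then be moved into some $V^j$ by multiplication with a nonzero element.

\subsection{The trace map}
Put $\omega_K=\Omega^N_{K/\F_p}$. A $p$-basis $x=(x_1,\dots,x_N)$ gives a generator $dx=dx_1\wedge\dots\wedge dx_N$. Let $q$ be a power of $p$. Every $f\in K$ is uniquely a sum $\sum f_\beta^qx^\beta$ with $0\le\beta_i<q$. The Cartier operator $T_q\colon\omega_K\to\omega_K$ is independent of $x$ and satisfies
\begin{equation}\label{e-trace}
T_q(fx^{q-1-\beta}dx)=f_\beta\,dx,
\end{equation}
where $q-1$ stands for $(q-1,\dots,q-1)$. It extends to $T_q\colon \omega_K^{1+ql}\to\omega_K^{1+l}$ by $T_q(\eta\xi^q)=T_q(\eta)\xi$. For a subring $A\subseteq K$, let $\omega_A\subseteq\omega_K$ be the $A$-span of the forms $df=df_1\wedge\dots\wedge df_N$ with $f_i\in A$.

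\subsection{The Mather ring}
Let $H\subset K$ be a linear system containing $1$. For $l\ge0$ and $j\in\Z$ put
$$
M_{l,j}=\bigcap_O\ \omega_O^{\,l}\,(HO)^j\subseteq\omega_K^l ,
$$
where $O$ runs over all valuation rings of $K$ containing $F$. The space $M_l=M_l(K/F):=M_{l,0}$ does not depend on $H$. We call $M=\bigoplus M_l$ the \emph{Mather ring}. Since $O$ is a valuation ring, each element of $\omega_O^{\,l}$ has the form $g(df)^l$ with $g,f_i\in O$.

\begin{lem}\label{l-mather}
Let $Y$ be a model on which $H$ generates an invertible sheaf $\mc H$.

$(1)$ If $V\subseteq M_{l,j}$ generates an invertible sheaf $\mc V$ on $Y$, then $H^0(\mc V^s\mc H^i)\subseteq M_{sl,sj+i}$.

$(2)$ $M_{l,j}\subseteq H^0(\mc O_Y(lK_Y)\otimes\mc H^j)$. If $X$ is a regular model, then $M_l=H^0(lK_X)$.

$(3)$ $T_q(M_{1+ql,qj})\subseteq M_{1+l,j}$.

$(4)$ If $H$ contains a $p$-basis $x$, then $dx\in M_{1,N+1}$.
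\end{lem}
\begin{proof}
Every $O$ dominates a local ring of any given model. This gives (1) and the inclusion $H^0(lK_X)\subseteq M_l$. For the rest of (2), take $O$ to be the local ring of a prime divisor.

For (3) we need $T_p(\omega_O)\subseteq\omega_O$. By results of Gabber \cite[Appendix A]{KST}, for a valuation ring $O$ of char $p$ the module $\Omega_{O/\F_p}$ is flat, and the inverse Cartier operators $\Omega^i_O\to H^i(\Omega^\bullet_O)$ are bijective. So $\Omega_O^{N+1}=0$, and $\Omega^N_O$ is additively generated by exact forms and forms $g^p(f_1\cdots f_N)^{p-1}df$. These are sent by $T_p$ to $0$ and $g\,df$ respectively.

For (4), let $h\in\{1,x_1,\dots,x_N\}$ generate $O+\sum x_iO$. Put $y_0=1/h$ and $y_i=x_i/h$. These lie in $O$, and
$$
y_0^{N+1}dx=\sum\pm\, y_i\,dy_0\wedge\dots\wedge\widehat{dy_i}\wedge\dots\wedge dy_N\in\omega_O.\qedhere
$$
\end{proof}

\subsection{Volume and birationality index}\label{ss-volume}
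Let $\vol(K/F)$ be the supremum of $\deg V/l^d$ over all linear systems $V\subseteq M_l$, $l\geq 1$. We say $K/F$ is of \emph{general type} if some $M_l$ with $l\ge1$ is birational, and we denote the least such $l$ by $m(K/F)$. By \ref{l-mather}(1), this is equivalent to $\vol(K/F)>0$. In that case it suffices to use birational $V$ in the supremum, as one sees from the systems $V^jM_m$.

Let $X$ be smooth projective over $k$. Then $\vol(k(X)/k)=\vol(K_X)$ by \ref{l-mather}(2) and Fujita approximation. The latter says that the volume of a big line bundle is the limit of the normalized degrees of its complete linear systems, and it holds in char $p$ by \cite{Takagi}.

Assume $M_m$ is birational. Pick $0\neq h\in M_m$ and a $p$-basis $x$ in $M_m/h$. By \ref{l-mather}(4),
$$
\theta:=h^{N+1}dx\in M_{1+(N+1)m}.
$$
Hence $M_l$ is birational for every $l\ge(N+3)m^2$.

\begin{lem}\label{l-model}
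Let $V\subseteq M_r$ be a linear system. Then there are a model $Y$ and an invertible sheaf $\mc N\subset\omega_K$, locally generated by a form $df$ with $f_i\in\mc O_Y$, such that $V\subseteq H^0(\mc N^r)$.
\end{lem}
\begin{proof}
For each $O$, write the members of a basis of $V$ as $g(df)^r$ with $g,f_i\in O$. The Zariski--Riemann space is quasi-compact, so finitely many such expressions suffice for all $O$. Take a model on which all the functions involved define morphisms to $\mathbb P^1$. Every point is the centre of some $O$, so near it one set of expressions consists of regular functions. Now take the normalized blowup of the image of $\Omega^N$ in $\omega_K$, and let $\mc N$ be the sheaf generated by this image.
\end{proof}

\begin{lem}\label{l-span}
Let $K/F$ be of general type and $\lambda\ge1$. Assume that for arbitrarily large $q$ there is $l\le\lambda q$ such that $M_l$ spans $\omega_K^l$ over $K^q$. Then $m(K/F)\le 3p(N+2)\lambda$.
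\end{lem}
\begin{proof}
Put $j=\lceil p\lambda\rceil+1$ and $q=pq'$. As $M_i\ne0$ for $i\gg0$, we can choose $q$ so that $M_{1+jq'}$ spans over $K^q$. Applying $T_{q'}$ shows that $M_{m_1}$ spans over $K^p$, where $m_1=1+j$. Pick $0\ne h\in M_{m_1}$. Then $M_{m_1}/h$ contains a $p$-basis $x$, and $\theta=h^{N+1}dx\in M$.

Choose $u$ with $M_{1+um_1}$ birational, and let $Q\ge u$ be a power of $p$. Let $gh^udx\in M_{1+um_1}$ and write $g=\sum g_\beta^Qx^\beta$. Multiply by $x^{Q-1-\beta}h^{(N+1)Q-u}\in M$ and apply $T_Q$. By \eqref{e-trace} we get $g_\beta\theta\in M$. So the ratios of $M_{1+(N+2)m_1}$ include the $x_i$ and all the $g_\beta$, and hence generate $K$.
\end{proof}

\section{Extension of pluricanonical forms}\label{s-extension}

In this section $L/F$ is a geometric function field with $d\ge1$. We fix a nonzero additive map $\phi\colon L\to L$ satisfying $\phi(f^qg)=f\phi(g)$. For a $p$-basis $x$ there is $g_0\in L^*$ with
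$$
\phi(f)=T_q(fg_0\,dx)/dx.
$$
We say $\phi$ is a \emph{trace} if $g_0=1$ for some $x$.

\subsection{$\phi$-algebras}\label{ss-algebras}
Let $S_u\subset L$ be finite-dimensional $F$-subspaces, indexed by $\Z_{\ge0}$ or $\Z_{\ge0}^2$, with $S_uS_v\subseteq S_{u+v}$. We call $S$ a \emph{$\phi$-algebra of degree $a$} if

$\bullet$ $\phi(S_{qu+a})\subseteq S_{u+a}$ for all $u$, and

$\bullet$ some $S_u$ is birational, and for each such $u$ there is $i\ge 0$ with $S_{iu+a}\neq0$.

The first condition implies $\phi^e(S_{q^eu+a})\subseteq S_{u+a}$ for all $e$.

\subsection{Test sheaves}\label{ss-test}
Let $Y$ be a normal variety with function field $L$. There is a smallest nonzero coherent subsheaf $\tau_Y\subset L$ with $\phi(\tau_Y)\subseteq\tau_Y$, and it is compatible with localization. It is the test ideal of the possibly non-effective divisor
$$
\Delta=\tfrac1{q-1}\operatorname{div}(g_0\,dx^{1-q})\sim_\Q-K_Y
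$$
(see \cite{ST}), and it equals $\mc O_Y(-\lfloor\Delta\rfloor)$ in codimension one. Minimality gives three properties:

$\bullet$ $\phi(\tau_Y)=\tau_Y$;

$\bullet$ $\sum_{e\ge 0}\phi^e(\mc F)=\tau_Y$ for every nonzero coherent $\mc F\subseteq\tau_Y$;

$\bullet$ $\tau_Y\mc O_{Y'}\subseteq\tau_{Y'}$ for every birational morphism $Y'\to Y$.

\begin{lem}\label{l-step}
Let $Y$ be a model. There is an ample invertible sheaf $\mc G$, depending only on $Y$ and $\phi$, with the following property. Let $S$ be a $\phi$-algebra of degree $a$, and let $W\subseteq S_u$ be a birational system generating an ample invertible sheaf $\mc L\subset L$.

$(1)$ If $\mc L\otimes\mc G^{-1}$ is nef, then $H^0(\tau_Y\mc L)\subseteq S_{u+a}$.

$(2)$ If $\mc L=\mc H^{d+1}$ with $\mc H$ globally generated, then $S_{u+a}\mc O_Y\supseteq\tau_Y\mc L$.
\end{lem}
\begin{proof}
The section ring of $\mc L$ is finite and birational over $\bigoplus W^j$. Multiply a nonzero homogeneous element of the conductor by a nonzero element of some $S_{i'u+a}$. This gives $c\in L^*$ and $i$ such that $cH^0(\mc L^{j-i})\subseteq S_{ju+a}$ for $j\ge i$. Put $\mc F=\tau_Y\cap c\mc L^{-i}$, so that $H^0(\mc F\mc L^j)\subseteq S_{ju+a}$.

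Finitely many of the sheaves $\phi^{e}(\mc F)$ sum to $\tau_Y$. By Serre vanishing, for $j\gg0$,
$$
H^0(\tau_Y\mc L^j)=\sum_e\phi^{e}H^0(\mc F\mc L^{jq^{e}})\subseteq S_{ju+a}.
$$
Therefore
\begin{equation}\label{e-step}
\phi^eH^0(\tau_Y\mc L^{q^e})\subseteq S_{u+a}\qquad\text{for }e\gg0.
\end{equation}

Let $\Fr$ be the $q$-Frobenius and $\mc B$ the kernel of $\phi\colon\Fr_*\tau_Y\to\tau_Y$. By Fujita vanishing \cite{Fujita}, there is an ample $\mc G$ such that $H^1(\mc B\otimes\mc G\otimes\mc P)=0$ for all nef $\mc P$. In case (1), the maps $\phi\colon H^0(\tau_Y\mc L^{q^{e+1}})\to H^0(\tau_Y\mc L^{q^e})$ are then surjective for all $e\ge0$, and we apply \eqref{e-step}.

In case (2), $\Fr^e_*(\tau_Y\mc L^{q^e})$ is $0$-regular with respect to $\mc H$ for $e\gg0$, hence globally generated. It surjects onto $\tau_Y\mc L$, and we apply \eqref{e-step} again.
\end{proof}

The next lemma takes the place of a log resolution of $\Delta$.

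\begin{lem}\label{l-round}
Let $V\subseteq M_r(L/F)$ be birational. Then there are a model $Y$, an invertible sheaf $\mc T\subseteq\tau_Y$ and $s\ge1$ such that $V^s\subseteq H^0(\mc T^{2rs})$ under some identification $\omega_L^{rs}\simeq L$. If $\phi$ is a trace, we can instead achieve $V\subseteq H^0(\mc T^r)$.
\end{lem}
\begin{proof}
\emph{Step 1.} Let $L'=L(y)$ with $y^{q-1}=g_0^{-1}$, and put $\xi=y\,dx$. Then $\phi(f)=T_q(f\xi)/\xi$ for $f\in L$. The extension $L'/L$ is cyclic of degree dividing $q-1$, and we call its eigenvectors \emph{homogeneous}. The projector $\pi\colon\omega_{L'}\to L\xi$ is an $\F_q$-linear combination of automorphisms, so it commutes with $T_q$.

Let $A$ be a normal finitely generated $F$-algebra with fraction field $L$, and let $A'$ be its normalization in $L'$. We claim that
\begin{equation}\label{e-crit}
u\in L,\quad u\xi\in\omega_{A'}\quad\Longrightarrow\quad u\in\tau_A.
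\end{equation}
Choose $0\ne c\in A$ with $\pi(c\,\omega_{A'})\subseteq\tau_A\xi$. Let $df\ne0$ with $f_i\in A'$. The $f_i$ form a transcendence basis over $k$, so $c$ divides a nonzero polynomial $P\in k[f]$ in $A'$. If $Q=q^e>\deg P$, then $T_Q(Pg\,df)=df$ for a suitable term $g\in k[f]$. As $\omega_{A'}$ is finitely generated, $\omega_{A'}\subseteq T_Q(c\,\omega_{A'})$ for $e\gg0$. Applying $\pi$ gives $u\xi\in T_Q(\tau_A\xi)=\tau_A\xi$, as claimed.

Take $Y,\mc N$ as in Lemma \ref{l-model}. If $\phi$ is a trace, take $y=1$. Then \eqref{e-crit} shows that $\mc T=\mc N/dx$ works.

\emph{Step 2.} In general, write $\mc N^{q-1}/\xi^{q-1}=\mc O_Y(-E)$. Let $D$ be an effective Cartier divisor with $\Supp E\subseteq\Supp D$, and fix an integer $\nu\ge1$. Let $O\supseteq F$ be a valuation ring of $L$, with integral closure $O'$ in $L'$. Near the centre of $O$, let $z$ be an equation of $D$, let $df$ generate $\mc N$, and put $w=df/\xi$. We will find $u\in L^*$ with
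\begin{equation}\label{e-local}
u\xi\in\omega_{O'}\qquad\text{and}\qquad (zw^\nu/u^\nu)^{q-1}\in O.
\end{equation}
If $z$ is a unit of $O$, then $w$ is a unit of $O'$ and $u=1$ works. Otherwise define
$$
v(g)=\sup\{i/j\mid j>0,\ g^j\in z^iO\}\in[-\infty,\infty].
$$
This extends to homogeneous elements of $L'$. The prime $\mf q=\sqrt{zO}$ equals $\{v>0\}$, the ring $O_{\mf q}$ equals $\{v\ge0\}$, and $v(w)$ is finite. It is enough to find $u$ of finite value with $u\xi\in\omega_{O'}$ and $v(u)<v(w)+1/\nu$. Since $u$ may be multiplied by elements of value $0$, we can assume $O=O_{\mf q}$.

Let $\Gamma\subseteq\R$ be the group of finite values on $L^*$. If $\Gamma$ is dense, choose $u$ with $v(w)<v(u)<v(w)+1/\nu$. Then $u\xi=(u/w)df\in\omega_{O'}$.

Now assume $\Gamma=\Z\gamma$ with $\gamma>0$. The finite values of homogeneous elements form a group $\Z\gamma/e$. Let $t$ be homogeneous of value $\gamma/e$. The field $O/\mf q$ has transcendence degree $<d$ over $F$, so $\Omega^N_{O/\mf q}=0$. Thus
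$$
df\in\mf q\,\Omega^N_O+d\mf q\wedge\Omega^{N-1}_O.
$$
As $\mf q\subseteq t^eO'$, we get $df\in t^{e-1}\omega_{O'}$. Choose $u$ with $v(w)-\gamma<v(u)\le v(w)$. Then $ut^{e-1}/w\in O'$, so $u\xi\in\omega_{O'}$.

\emph{Step 3.} The conditions \eqref{e-local} already hold with $O$ replaced by some normal finitely generated subalgebra $A$, so $u\in\tau_A$ by \eqref{e-crit}. As in Lemma \ref{l-model}, finitely many $A$ suffice, and there is a model $Y'\to Y$ each of whose local rings contains one of them. Let $\mc T$ be the invertible sheaf generated by $\tau_{Y'}$ on its normalized blowup $Y''$. By \ref{ss-test} and \eqref{e-local},
$$
\mc T\subseteq\tau_{Y''}\qquad\text{and}\qquad \mc T^{(q-1)\nu}\supseteq\mc O_{Y''}(-\nu E-(q-1)D).
$$
Replacing $V$ with $V^{q-1}$, we can assume $r=(q-1)\rho$. Then $V/\xi^r\subseteq H^0(-\rho E)$, so $-E$ is big. Choose $s$ and a nonzero section $c$ of $-s\rho E-(q-1)D$ on $Y$, and apply the construction with $\nu=2s\rho$. We get $c\,(V/\xi^r)^s\subseteq H^0(\mc T^{2rs})$.
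\end{proof}

\begin{prop}\label{p-extension}
Let $S$ be a $\phi$-algebra of degree $a$, and let $V\subseteq M_r(L/F)$ be birational. Then there are $s\ge1$ and $u_0$ such that, for every $j$, the space $S_{u_0+2rsja}$ contains $V^{sj}$ under some identification $\omega_L^{rsj}\simeq L$. If $\phi$ is a trace, there is $u_0$ such that $S_{u_0+rja}$ contains $V^j$ in the same sense for every $j$.
\end{prop}
\begin{proof}
By Lemma \ref{l-round}, it is enough to treat a system $U\subseteq H^0(\mc T^b)$, with $\mc T\subseteq\tau_Y$ invertible, and to show that $S_{u_0+bja}$ contains a nonzero multiple of $U^j$. Passing to a higher model, we can assume $U$ generates an invertible sheaf.

Choose an invertible $\mc A\subset L$ such that $\mc A\mc T^i$ is very ample and $\mc A\mc T^i\otimes\mc G^{-1}$ is nef for $0\le i<b$. After multiplying $\mc A$ by an element of $L^*$, we have $H^0(\mc A)\subseteq S_{u_0}$ for some $u_0$. We claim that
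$$
U^jH^0(\mc A\mc T^i)\subseteq S_{u_0+(bj+i)a}\qquad(j\ge0,\ 0\le i\le b).
$$
For $i<b$, Lemma \ref{l-step}(1), with $W$ the left hand side, leads from $(j,i)$ to $(j,i+1)$. The case $(j,b)$ implies the case $(j+1,0)$, since $UH^0(\mc A)\subseteq H^0(\mc A\mc T^b)$.
\end{proof}

\subsection{Inseparability}\label{ss-insep}
Assume $F$ is algebraically closed in $L$, and put $L_j=L\cdot F^{1/p^j}$. Taking $p^j$-th powers shows that $F^{1/p^j}$ is algebraically closed in $L_j$. Let $e(L/F)$ be the least $j$ such that $L_j/F^{1/p^j}$ is separable.

The \emph{reduced degree} of a linear system is the degree of the system it spans in $L\cdot\overline F/\overline F$. The quotient of the degree by the reduced degree is the length of $L\otimes_F\overline F$, which is at most $p^{Ne(L/F)}$.

\begin{prop}\label{p-insep}
Assume $F$ is algebraically closed in $L$. Let $S$ be a $\Z_{\ge0}$-graded $\phi$-algebra of degree $a\le m$, with $S_m$ birational. Assume that the birational systems in $S_l$, for $l\le(d+3)m$, have reduced degree $\le D_0$. Then $e(L/F)\le(N+2)D_0$.
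\end{prop}
\begin{proof}
Let $Y$ be the normalization of the image of $S_m$, and $H$ the hyperplane class. All intersection numbers below are computed after pulling back to the normalization of $(Y_{\overline F})_{\rm red}$.

Let $B$ be the nef class defined by $S_{a+(d+1)m}$ on a higher model. By Lemma \ref{l-step}(2) and \ref{ss-test},
$$
K_Y\cdot H^{d-1}\le-\lfloor\Delta\rfloor\cdot H^{d-1}\le B\cdot H^{d-1}\le(B+H)^d\le D_0.
$$

Let $Y_j$ be the normalization of $Y$ in $L_j$. We now argue as in \cite{JW}. Choose $b_1,\dots,b_\rho\in F^{1/p}$ forming a $p$-basis of $L_1/L$, and let $\partial_i$ be the dual derivations. Let $C_0\ge0$ be the divisor of the section $db_1\wedge\dots\wedge db_\rho$ of $\det\Omega_{Y_1/Y}^{\vee\vee}$. The canonical divisor formula for purely inseparable morphisms of height one \cite{Ekedahl2,PW} gives
$$
K_Y|_{Y_1}\sim K_{Y_1}+(p-1)C_0.
$$

Suppose $C_0=0$. Then for every $b\in F^{1/p}$ the function $\partial_ib$ is regular on $Y_1$, so it lies in $F^{1/p}$. Write $b=\sum c_Ib^I$, where $c_I\in L$ and the $b^I$ are the monomials in the $b_i$ with exponents $<p$. Successive differentiation shows $c_I\in L\cap F^{1/p}=F$. So $[F^{1/p}:F]=[L_1:L]$, that is, $L/F$ is separable.

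The same reasoning applies at every level. Thus each of the first $e=e(L/F)$ levels contributes a nonzero effective integral divisor. Also, $K_{Y_e}+(N+1)H$ is linearly equivalent to an effective divisor by Lemma \ref{l-mather}(2),(4). Therefore
$$
(p-1)e\le(K_Y+(N+1)H)\cdot H^{d-1}\le(N+2)D_0.\qedhere
$$
\end{proof}

\section{Volumes in bounded families}\label{s-families}

\subsection{Limits of function fields}\label{ss-limit}
Let $K_i/F_i$ be a sequence of geometric function fields with the same $d$ and $N$. Assume each has a birational system $H_i\ni1$ of degree $\le D$. Choose a $p$-basis $x_i$ in $H_i$. Since $K_i/F_i(x_i)$ is finite separable and $F_i$ is infinite, there is a primitive element $y_i\in H_i$.

Fix a non-principal ultrafilter; ``almost all $i$'' and $\lim$ refer to it. Let $F_\infty$ be the ultraproduct of the $F_i$. Inside the ultraproduct of the $K_i$, put
$$
K_\infty=F_\infty(x,y),\qquad H=\langle1,x,y\rangle .
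$$
Any $d+1$ of the coordinates $(x_i,y_i)$ satisfy an equation of degree $\le D$. So $K_\infty/F_\infty$ has transcendence degree $d$. Thus $[K_\infty:K_\infty^p]=p^N$, and the $p$-independent set $x$ is a $p$-basis.

By van den Dries--Schmidt \cite{vdDS}, generators of a prime ideal in a polynomial ring over $F_\infty$ specialize, for almost all $i$, to generators of a prime ideal of the same dimension. Applied to the ideal of $(x,y)$, this shows that it specializes to the ideal of $(x_i,y_i)$.

Any finite amount of data on $K_\infty$ is defined over a finitely generated $\overline{\F}_p$-subalgebra $B\subset F_\infty$. The algebra $B$ maps to $F_i$ for almost all $i$, and we are free to invert any nonzero element of $B$. So a model of $K_\infty$ spreads out to a flat projective family whose base change to $F_i$ is, for almost all $i$, irreducible and generically reduced with function field $K_i$.

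\begin{lem}\label{l-specialize}
We have $\vol(K_\infty/F_\infty)\le\lim\vol(K_i/F_i)$. If $K_\infty/F_\infty$ is of general type, then $m(K_i/F_i)\le m(K_\infty/F_\infty)$ for almost all $i$.
\end{lem}
\begin{proof}
Let $\eta\in M_l(K_\infty/F_\infty)$. Its coefficient with respect to $dx^l$ defines forms $\eta_i$. Suppose that for almost all $i$ there is a valuation ring $O_i\supseteq F_i$ with $\eta_i\notin\omega_{O_i}^{\,l}$. The ultraproduct of the $O_i$ meets $K_\infty$ in a valuation ring $O\supseteq F_\infty$. So $\eta=g(df)^l$ with $g,f_j\in O$. The derivations $\partial/\partial x_j$ are induced by those of the $K_i$, so this identity holds for almost all $i$, a contradiction.

Hence a linear system in $M_l(K_\infty/F_\infty)$ specializes into $M_l(K_i/F_i)$ for almost all $i$. Its degree is preserved by flatness. If it is birational, then $x,y$ are rational functions in its ratios, and this property specializes too.
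\end{proof}

The next result gives the opposite inequality for individual indices, not only in the limit.

\begin{prop}\label{p-perfect}
Assume the $F_i$ are countable and algebraically closed. Then $\vol(K_i/F_i)\le\vol(K_\infty/F_\infty)$ for almost all $i$.
\end{prop}
\begin{proof}
\emph{Step 1.} Here $N=d$, and $K_\infty$ is defined by one equation $P(x,y)=0$ with coefficients in some $B$. Fix any index $i$ such that $B\to F_i$ is defined and takes $P$ to the equation of $K_i$, with the same degree in $y$. Almost all $i$ qualify.

The field $F_\infty$ is algebraically closed of infinite transcendence degree. So $B\to F_i$ extends to a place of $F_\infty$ with residue field $F_i$. Take its Gauss extension to $F_\infty(x)$. As the reduction of $P$ is irreducible and separable, this extends to a valuation ring $O$ of $K_\infty$ with residue field $K_i$ and the same value group as $F_\infty$.

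Since $x$ reduces to a $p$-basis, the value of $\sum f_\beta^px^\beta$ is the least value of the $f_\beta^p$. Hence $T_p$ preserves $O\,dx$ and induces the trace $\phi$ of $K_i$.

\emph{Step 2.} Let $M_{l,j}$ refer to $K_\infty$ and $H$. Let $S_{l,j}\subset K_i$ be the image of $(M_{l,j}/dx^l)\cap O$. Linearly independent elements of $S_{l,j}$ have linearly independent lifts, and $S_{l,j}\ne0$ whenever $M_{l,j}\ne0$.

We claim that $S$ is a $\phi$-algebra of degree $(1,0)$. The first condition of \ref{ss-algebras} follows from Lemma \ref{l-mather}(3), and $S_{0,1}$ is birational. If $S_u$ is birational, then $M_u$ generates a big line bundle on some model. By Kodaira's lemma and \ref{l-mather}(1), $M_{su-(0,N+1)}\ne0$ for some $s$. Multiplying by $dx$ gives $M_{su+(1,0)}\neq0$, which proves the claim.

\emph{Step 3.} Let $V\subseteq M_r(K_i/F_i)$ be birational. By Proposition \ref{p-extension} there is $(l_0,j_0)$ such that $S_{l_0+rn,j_0}$ contains a nonzero multiple of $V^n$ for every $n$. Lift a basis of it, and let $W\subseteq M_{l_0+rn,j_0}$ be the span of the lifts. Then $\dim W^s\ge\dim V^{ns}$ for all $s$, so $\deg W\ge n^d\deg V$.

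Let $\mc W,\mc H$ be the nef classes defined by $W,H$ on a model of $K_\infty$. Lemma \ref{l-mather}(2), applied on one fixed model, shows that $cn\mc H-\mc W$ is effective for a constant $c$ independent of $n$. Hence $\mc W^{d-1}\cdot\mc H=O(n^{d-1})$. Siu's inequality for a difference of nef classes \cite[2.2.15]{Lazarsfeld}, whose proof works in any characteristic, gives
$$
\vol(\mc W-j_0\mc H)\ge\mc W^d-dj_0\,\mc W^{d-1}\cdot\mc H\ge n^d\deg V-O(n^{d-1}).
$$
By \ref{l-mather}(1), the sections of $s(\mc W-j_0\mc H)$ lie in $M_{s(l_0+rn)}$. Applying Fujita approximation and letting $n\to\infty$, we get $\vol(K_\infty/F_\infty)\ge\deg V/r^d$.
\end{proof}

\begin{proof}(of Theorem \ref{t-bounded})
Let $X_i$ be a sequence of varieties as in the theorem. We can assume their ground fields are countable, and we form $K_\infty$ from their function fields. By \ref{ss-volume}, \ref{l-specialize} and \ref{p-perfect}, for almost all $i$ we have
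$$
0<\vol(K_{X_i})\le\vol(K_\infty/F_\infty)\le\lim\nolimits_j\vol(K_{X_j}).
$$
So the volumes are not strictly decreasing. Moreover, $K_\infty/F_\infty$ is of general type, so the numbers $m(K_i/F_i)$ do not tend to infinity. As the sequence was arbitrary, the volumes satisfy the DCC and $m$ is bounded. Now apply the last sentence of \ref{ss-volume}.
\end{proof}

Over imperfect fields, a place compatible with $p$-bases need not exist. We use a regular model instead.

\begin{prop}\label{p-imperfect}
Assume $\mathrm{Res}_d$. In the setting of \ref{ss-limit}, if all the $K_i/F_i$ are of general type, then so is $K_\infty/F_\infty$.
\end{prop}
\begin{proof}
Let $X$ be a regular model of $K_\infty$. Spread it out to a flat projective family $\mc X\to\Spec B$ with $\mc X$ and $B$ regular. Regularity of $X$ is expressed by the Jacobian criterion, if we include the derivations dual to a $p$-basis of $F_\infty$. This amounts to finitely many identities, so $\mc X\otimes_BF_i$ is a regular model of $K_i$ for almost all $i$.

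Thus some fibre $\mc X_b$ is regular and integral with big canonical divisor. We must show that the generic fibre has big canonical divisor. We can assume $b$ is not the generic point. Blow up $b$ and localize at the exceptional divisor; the residue field changes by a purely transcendental extension. So we can assume the base is a discrete valuation ring, with uniformizer $t$ and closed fibre $\mc X_b$. The total space is still regular.

Let $L$ be the function field of $\mc X_b$ and $\mc H$ a sufficiently ample line bundle on $\mc X$. Let $x$ lift a $p$-basis of $L$. At the generic point of $\mc X_b$, trivialize $\omega_{\mc X}$ by $dt\wedge dx$ and $\mc H$ by any local generator. Let $S_{l,j}\subset L$ be the image of $H^0(\omega_{\mc X}^l\otimes\mc H^j)$. Its dimension is the dimension of the corresponding space of sections on the generic fibre.

The operator $T_p(t^{p-1}\,\cdot\,)$ induces a trace $\phi$ on $L$. It makes $S$ a $\phi$-algebra of degree $(1,0)$; the second condition of \ref{ss-algebras} follows from Kodaira's lemma on the generic fibre. By Proposition \ref{p-extension}, $\dim S_{l_0+rn,j_0}$ grows at least like $n^d$ for some fixed $l_0,j_0,r$. So the canonical divisor of the generic fibre is big, and hence so is $K_X$.
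\end{proof}

\section{Bounding the degree of the pluricanonical image}\label{s-fibration}

The next proposition is unconditional. Its proof occupies this section.

\begin{prop}\label{p-gap}
Given $N$ and $m_0$, there is $C$ with the following property. Let $K/F$ be a geometric function field of general type with $[K:K^p]=p^N$ and $F$ algebraically closed in $K$. Assume $m(K/F_1)\le m_0$ for every field $F\subsetneq F_1\subsetneq K$ which is algebraically closed in $K$. Then $m=m(K/F)$ satisfies
$$
m\le C\qquad\text{or}\qquad m^d\vol(K/F)\le C.
$$
\end{prop}

Note that each $K/F_1$ is of general type, since $M(K/F)\subseteq M(K/F_1)$.

\subsection{Points and derivatives}\label{ss-points}
Let $h,x,\theta$ be as in \ref{ss-volume}. Let $\Omega\supset k$ be algebraically closed of infinite transcendence degree, and put $A=K\otimes_k\Omega$. This is a regular Noetherian domain.

By a \emph{point} of $\Spec A$ we mean an $\Omega$-point, that is, a $k$-embedding $\sigma\colon K\to\Omega$. Points are dense in every closed subset, and $\Aut(\Omega/k)$ acts transitively on them. The dimension of an irreducible closed subset is the transcendence degree of its function field over $\Omega$. Elements of $M_l\otimes_k\Omega$ are called \emph{sections of weight $l$}. We regard them as elements of $A$ by dividing by $dx^l$. Nonzero elements of $M_l$ are units of $A$.

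Let $D_\alpha$ be the Hasse derivatives with respect to $x$, extended $\Omega$-linearly. We claim that if $fh^j$ is a section and all $\alpha_i<q$, then
\begin{equation}\label{e-der}
D_\alpha(f)\,\theta^qh^{q(\lceil j/q\rceil+N)}\ \text{ is a section of weight }\le jm+(2N+3)qm.
\end{equation}
We can assume $f=\sum f_\beta^qx^\beta\in K$. Put $u=\lceil j/q\rceil$. The form $fx^{q-1-\beta}h^{q(u+N+1)}dx$ lies in $M$. Applying $T_q$ gives $f_\beta\theta h^u\in M$. Since $D_\alpha f=\sum f_\beta^qD_\alpha(x^\beta)$, the claim follows.

For a point $\sigma$ and $t>0$, let $Z_\sigma(t)\subseteq\Spec A$ be the common zero locus of all sections $s$, of any weight $l\ge1$, with $\ord_\sigma s>tl/m$. It contains $\sigma$ and increases with $t$. Put $c=4N+6$.

\begin{lem}\label{l-order}
If $\rho\in Z_\sigma(t)$ is a point and $s$ is a nonzero section of weight $l\geq 1$, then
$$
\ord_\sigma s\le tl/m+(1+ct)\ord_\rho s.
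$$
In particular, $Z_\rho(t')\subseteq Z_\sigma(t+(1+ct)t')$.
\end{lem}
\begin{proof}
Put $n=\ord_\rho s$. The case $n=0$ is the definition. Otherwise, replacing $s$ with a power, we can assume $s=fh^j$ and $n<q\le2n$ for some $q$. Choose $\alpha$ with $|\alpha|=n$ such that $D_\alpha f$ does not vanish at $\rho$. By \eqref{e-der} and the definition of $Z_\sigma(t)$,
$$
\ord_\sigma s-n\le\ord_\sigma D_\alpha f\le t\big(l/m+(2N+3)q\big).
$$
This is the inequality. For the last statement, apply it to sections which do not vanish at a given point of $Z_\rho(t')$.
\end{proof}

\begin{lem}\label{l-fibration}
Let $\mu\colon[1,\infty)\to[1,\infty)$ be any function. There is a number $t$, lying in a finite set determined by $N$ and $\mu$, and there is a field $F\subseteq F_1\subseteq K$, algebraically closed in $K$, with the following property. For a point $\sigma$, let $Z\subseteq\Spec A$ be the irreducible closed set defined by the elements $f-\sigma(f)$, $f\in F_1$. Then

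$\bullet$ $Z\subseteq Z_\sigma(t)$, and

$\bullet$ $Z$ is a component of the common zero locus of finitely many sections of some weight $l$, each of order $\ge\mu(t)l/m$ along $Z$.
\end{lem}
\begin{proof}
Let $\delta(t)$ be the largest dimension of a component of $Z_\sigma(t)$ through $\sigma$. It is independent of $\sigma$, non-decreasing, and at most $N$. Put
$$
t'=t+(1+ct)\mu(t),\qquad t''=t+(1+ct)t'.
$$
Start with $t=1$ and iterate $t\mapsto t''$. After at most $N$ steps we reach $t$ with $\delta(t)=\delta(t'')$.

Let $Z_\sigma$ be a component of $Z_\sigma(t)$ through $\sigma$ of dimension $\delta(t)$. It is also a component of $Z_\sigma(t'')$. Let $\rho\in Z_\sigma$ be a point on no other component of $Z_\sigma(t'')$. By Lemma \ref{l-order}, $Z_\rho(t')\subseteq Z_\sigma$ near $\rho$. But $Z_\rho(t)$ has dimension $\delta(t)$ at $\rho$. So $Z_\sigma$ is the only component through $\rho$ of both $Z_\rho(t)$ and $Z_\rho(t')$.

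By transitivity, this uniqueness holds at every point. Thus $Z_\sigma$ is well defined for all $\sigma$, it is a component of $Z_\sigma(t')$, and $Z_\rho=Z_\sigma$ for all points $\rho$ in a dense open subset of $Z_\sigma$.

Choose finitely many sections of a common weight $l$, of order $>t'l/m$ at $\sigma$, which define $Z_\sigma(t')$. By Lemma \ref{l-order} they have order $\ge\mu(t)l/m$ at every point of $Z_\sigma$, hence along $Z_\sigma$.

It remains to identify $Z_\sigma$. Let $\Omega_\sigma\supseteq k$ be the smallest field of definition of its prime ideal; it is finitely generated over $k$. An automorphism $\gamma$ takes $Z_\sigma$ to $Z_{\gamma\sigma}$, and it preserves $Z_\sigma$ if and only if it fixes $\Omega_\sigma$ pointwise. So $\Aut(\Omega/\sigma K)$ fixes $\Omega_\sigma$, and therefore $\Omega_\sigma^q=\sigma(F_0)$ for some $q$ and some subfield $F_0\subseteq K$. Now $Z_\rho=Z_\sigma$ if and only if $\rho$ and $\sigma$ agree on $F_0$. It follows that $Z_\sigma$ is defined by the elements $f-\sigma(f)$, $f\in F_0$.

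As $Z_\sigma$ is irreducible, the algebraic closure $F_1$ of $F_0$ in $K$ is purely inseparable over $F_0$, and it defines the same set. Finally, for $f\in F$ all the $(f-\sigma(f))^jh$ are sections of weight $m$. So $f$ is constant on $Z_\sigma$, and hence $f\in F_1$.
\end{proof}

\begin{proof}(of Proposition \ref{p-gap})
\emph{Step 1.} Put $C_2=3p(N+2)(2m_0N+2)$, and define the following functions of $t$:
\begin{align*}
C_1&=(2N+6)t+(1+ct)N+1, & D_0&=N!\,C_1^N(N+3)^N,\\
e_0&=\lceil(N+2)D_0\rceil, & \mu&=2NC_2\,p^{e_0+1}.
\end{align*}
Let $t,F_1,Z$ be given by Lemma \ref{l-fibration}. The numbers above are then bounded in terms of $N,m_0,p$. We can assume $m>6C_2$.

Identify $F_1$ with $\sigma(F_1)$. Let $\mf p$ be the prime ideal of $Z$, let $\delta=\dim Z$, and put $\kappa=N-\delta$ and $e=e(K/F_1)$.

\emph{Step 2.} In this step we construct special sections. Let $0\le e'\le\min\{e,e_0+1\}$ and put $F'=F_1^{1/p^{e-e'}}$. Let $(R,\mf m)$ be the localization of $K\otimes_kF'$ at the contraction of $\mf p$. It is regular of dimension $\kappa$, with residue field $L=K\cdot F'$.

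We claim that finitely many elements of some $M_l\otimes_kF'$, each of order $\ge\mu l/(mp^{e'})$ in $R$, generate an $\mf m$-primary ideal. If $e'=0$, then $L\otimes_{F'}\Omega$ is a domain, so $\mf p$ and its symbolic powers are defined over $F'$. We take the components of the sections of Lemma \ref{l-fibration} with respect to a basis of $\Omega/F'$. For general $e'$ we take the $p^{e'}$-th powers of these components.

Put $a=\lceil m/(2C_2)\rceil+2$, so that $a\le m$. We next show:
\begin{itemize}
\item[$(*)$] for $q\gg0$ and every $w\ge(q-1)(a-1)$, some $s\in M_w\otimes_kF'$ generates the socle of $R/\mf m^{[q]}$.
\end{itemize}
Take a monomial in the above elements which is not in $\mf m^{[q]}$ and has maximal degree. Since $\mf m^{\kappa(q-1)+1}\subseteq\mf m^{[q]}$, its weight is at most
$$
N(q-1)mp^{e'}/\mu\le(q-1)(a-2).
$$
Modulo $\mf m^{[q]}$ it is killed by a power of $\mf m$ independent of $q$. Also, $\mf m$ is generated by finitely many homogeneous elements of $M\otimes_kF'$. Multiplying by boundedly many of these, we reach the socle. Finally, we adjust the weight using a nonzero element of $M$. This proves $(*)$.

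\emph{Step 3.} Let $S_l\subset L$ be the image of $M_l\otimes_kF'$. We show that $S$ is a $\phi$-algebra of degree $a$ for some $\phi$.

Let $\Phi$ be the tensor product of the traces of $K$ and $F'$ at level $q$, for $x$ and some $p$-basis of $F'$. The two $p$-bases together form a $p$-basis of $R$. Hence $\Phi(gR)\subseteq\mf m$ if and only if $g\in\mf m^{[q]}$. Take $s$ as in $(*)$, of weight $(q-1)(a-1)$. Then $\Phi(s\,\cdot\,)$ preserves $\mf m$ and induces a nonzero map $\phi\colon L\to L$. Since
$$
qu+a+(q-1)(a-1)=1+q(u+a-1),
$$
Lemma \ref{l-mather}(3) gives $\phi(S_{qu+a})\subseteq S_{u+a}$. The second condition of \ref{ss-algebras} holds because $S_l$ is birational for $l=m$ and for all $l\gg0$.

\emph{Step 4.} We bound the reduced degrees. Let $G_l$ be the image of $M_l\otimes_k\Omega$ in the function field of $Z$. By $(*)$ with $e'=0$, for $q\gg0$ there is a section $fh^{2q}$ generating the socle of $A_{\mf p}/\mf p^{[q]}A_{\mf p}$.

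Renumber $x$ and choose regular parameters $z_1,\dots,z_\kappa$ of $A_{\mf p}$ with $\partial z_i/\partial x_j\equiv\delta_{ij}$ modulo $\mf p$ for $i,j\le\kappa$. Modulo $\mf p^{[q]}$, the element $f$ is a unit times $z^{q-1}$. Consider those $\alpha$ with $\alpha_i<q$ for $i\le\kappa$ and $\alpha_i=0$ for $i>\kappa$. The operator $D_\alpha$ preserves $\mf p^{[q]}A_{\mf p}$, and the leading form of $D_\alpha f$ in $A_{\mf p}/\mf p^{[q]}A_{\mf p}$ is a unit times $z^{q-1-\alpha}$.

Multiply the $q^\kappa$ corresponding sections \eqref{e-der} by lifts of a basis of $G_{qm}$. The products are linearly independent over $\Omega$ modulo $\mf p^{[q]}A_{\mf p}$, and they have a common weight $\le(2N+6)qm$. A nonzero element of their span has order $\le Nq$ along $Z$, hence at some point of $Z$. By Lemma \ref{l-order}, it has order $<C_1q$ at $\sigma$. So the span embeds in a space of jets at $\sigma$, and
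$$
q^\kappa\dim G_{qm}\le(C_1q+1)^N.
$$
Letting $q\to\infty$, we see that every birational system in $S_l$ has reduced degree at most
\begin{equation}\label{e-red}
N!\,C_1^N(l/m)^\delta.
\end{equation}

\emph{Step 5.} Suppose $e>e_0$; in particular $\delta\ge1$. Take $e'=e_0+1$. Then $e(L/F')=e_0+1$, which contradicts Step 3, \eqref{e-red} and Proposition \ref{p-insep}. So $e\le e_0$. From now on we take $e'=e$, so that $F'=F_1$, $L=K$ and $S_l=F_1M_l$.

If $F_1=F$, then \eqref{e-red} and \ref{ss-insep} give $m^d\vol(K/F)\le p^{Ne_0}N!\,C_1^N$, and we are done.

\emph{Step 6.} Assume $F_1\ne F$; we will reach a contradiction. We claim that for $q\gg0$, the space $F_1M_l$ spans $\omega_K^l$ over $K^q$ for some $l\le2m_0Naq+O(1)$. This is clear if $F_1=K$. Otherwise $V=M_r(K/F_1)$ is birational for some $r\le m_0$. Its ratios with respect to a fixed element contain a $p$-basis, so $V^{Nq}$ spans over $K^q$. The claim now follows from Proposition \ref{p-extension}.

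Let $b$ be a $p$-basis of $F_1$. We have
$$
R/\mf m^{[q]}=K\otimes_{F_1^q}F_1=\bigoplus_\beta K\otimes b^\beta ,
$$
and its socle is spanned over $K$ by
$$
\prod_i(b_i\otimes1-1\otimes b_i)^{q-1}=\sum_\beta b^{q-1-\beta}\otimes b^\beta .
$$
The image of $M_w\otimes_kF_1$ is $\bigoplus F_1^qM_w\otimes b^\beta$. Apply $(*)$ with $w=aq$ and compare coefficients. We get $\eta\ne0$ with $b^{q-1-\beta}\eta\in F_1^qM_w$ for all $\beta$. Thus $F_1\eta\subseteq K^qM_w$, and $M_{l+w}$ spans $\omega_K^{l+w}$ over $K^q$.

For $q\gg0$ we have $l+w\le(2m_0N+2)aq$. By Lemma \ref{l-span},
$$
m\le C_2a\le m/2+3C_2 .
$$
This contradicts $m>6C_2$.
\end{proof}

\section{Proofs of \ref{t-n} and \ref{t-4}}\label{s-proofs}

\begin{proof}(of Theorem \ref{t-n})
We first show, by induction on $d\le n-1$, that $m(K/F)$ is bounded on geometric function fields of general type with transcendence degree $d\ge1$ and $N\le n$. Replacing $F$ with its algebraic closure in $K$ changes neither $M$ nor $m$.

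Suppose $m_i=m(K_i/F_i)\to\infty$. We can assume $N$ is constant. By the induction hypothesis and Proposition \ref{p-gap}, the birational systems $M_{m_i}(K_i/F_i)$ have bounded degree, so we can form $K_\infty/F_\infty$. It is of general type by Proposition \ref{p-imperfect}. This contradicts Lemma \ref{l-specialize}.

Now let $X$ be a smooth projective variety of general type of dimension $d\le n$ over $k$, and put $m=m(k(X)/k)$. By the above, Proposition \ref{p-gap} applies to $k(X)/k$ with a uniform $m_0$. So either $m\le C$, or $X$ is birational to a subvariety of degree $\le C$. In the second case $m$ is bounded by Theorem \ref{t-bounded}. By \ref{ss-volume}, there is therefore $r=r(n,p)$ such that $|lK_X|$ is birational for all $l\ge r$.

If $\vol(K_X)\le v$, then the image of $|rK_X|$ has degree $\le r^dv$. So such $X$ are birationally bounded, and their volumes satisfy the DCC by Theorem \ref{t-bounded}. As any decreasing sequence of volumes is bounded above, the theorem follows.
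\end{proof}

\begin{proof}(of Theorem \ref{t-4})
Apply Theorem \ref{t-n} with $n=4$, using $\mathrm{Res}_3$ \cite{CP}.
\end{proof}

\end{document}
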